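\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\id}{\operatorname{id}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Shape theory and the lifting property]{Shape theory, the lifting property and the Connes--Higson map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a separable $C^*$-algebra. We show that all extensions of $A$ by stable $\sigma$-unital $C^*$-algebras are semi-invertible if and only if $A$ is shape equivalent to a separable $C^*$-algebra with the lifting property. For such $A$ the Connes--Higson map $\Ext^{-1/2}(A,B)\to[[SA,B]]$ is an isomorphism. Manuilov and Thomsen asked whether this map is always an isomorphism. We show that for every separable stable $B$ which is non-zero in $E$-theory there is a separable $A$ for which it is neither injective nor surjective. The construction also shows that no automorphism of the Calkin algebra reverses the Fredholm index.
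\end{abstract}

\maketitle

\section{Introduction}

The theories of Brown, Douglas and Fillmore, \cite{BDF}, and Kasparov, \cite{K1}, classify the invertible extensions of a separable $C^*$-algebra $A$. All extensions are invertible when $A$ has the lifting property (LP) of Kirchberg, \cite{Ki1}, but not when $A$ is the reduced $C^*$-algebra of the free group $\mathbb F_2$, \cite{HT}. Manuilov and Thomsen have developed a theory of wider scope, in which an extension counts as trivial when it is split by an asymptotic homomorphism. The direct summands of such extensions are called \emph{semi-invertible}. They give rise to a group $\Ext^{-1/2}(A,B)$, which the construction of Connes and Higson, \cite{CH}, maps to $E$-theory:
\begin{equation}\label{CH}
CH:\ \Ext^{-1/2}(A,B)\to[[SA,B]].
\end{equation}
This theory raises two basic problems. One is to determine the algebras $A$ all of whose extensions are semi-invertible. The other is to decide whether (\ref{CH}) is always an isomorphism. Both are left open in \cite{MT5}, and the second appears already in \cite{MT2}.

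The earlier work provides sufficient conditions. Semi-invertibility is automatic for suspensions, \cite{MT1}, for reduced $C^*$-algebras of free products of amenable groups, \cite{ST}, and for various amalgamated free products, \cite{MT4}. It fails for an algebra constructed by Wassermann from a group with property (T), \cite{W}, \cite{MT3}; see \cite{S2} for a recent treatment based on homotopy lifting. In \cite{MT5} Manuilov and Thomsen paired $\Ext^{-1/2}$ with asymptotic homomorphisms. They deduced that automatic semi-invertibility passes from $A'$ to $A$ when $A$ is homotopy symmetric relative to $A'$, for example shape equivalent to $A'$. They also deduced that (\ref{CH}) is an isomorphism when $A$ is homotopy symmetric or shape dominated by a nuclear algebra.

The first purpose of this paper is to turn the main theorem of \cite{MT5} into a characterisation. We show in Theorem \ref{main} that \emph{all extensions of $A$ by stable $\sigma$-unital algebras are semi-invertible if and only if $A$ is shape equivalent to a separable algebra with the LP}. Moreover, it suffices to test the extensions by the single algebra $C^*(\mathbb F_\infty)\otimes\K$. The sufficiency of the shape condition is an application of \cite{MT5}; the new part is its necessity. As a consequence, (\ref{CH}) is an isomorphism whenever semi-invertibility is automatic.

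We then answer the second question in the negative. Theorem \ref{counter} says that \emph{for every separable stable $B$ with $E(B,B)\neq0$ there is a separable $A$ such that (\ref{CH}) is neither injective nor surjective}. This includes $B=\K$. The condition on $B$ cannot be weakened, since the target of (\ref{CH}) vanishes when $E(B,B)=0$. It was known from \cite{MT3} that the homotopy classes of \emph{all} extensions need not form a group, but that says nothing about (\ref{CH}).

Our examples start from Wassermann's algebra, with multiplicities as in \cite{MT3}. Two further ideas come from that paper: a connectedness argument which makes a Kazhdan projection vanish, and the comparison of multiplicities with dimensions. The use of property (T) and the minimal tensor product to separate $KK$-theory from $E$-theory goes back to Skandalis, \cite{Sk}. What we add is an isometry which commutes with the group. It produces a $K_1$-class which unsuspended asymptotic homomorphisms must transport, while $E$-theory classes need not.

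The same isometry settles a question from Remark 1.6 (ii) of \cite{BDF}, namely whether the Calkin algebra has an automorphism which reverses the index, cf. \cite{FH}. Outer automorphisms exist under the continuum hypothesis, \cite{PW}, and it is consistent with ZFC that there are none, \cite{F1}. We show in Corollary \ref{calkin}, without additional axioms, that an index-reversing automorphism does not exist. We have not found this in the literature, although property (T) has been applied to the Calkin algebra by Farah, \cite{F2}.

\section{Lifting and asymptotic splitting}

\subsection{Asymptotic homomorphisms and extensions}
We write $\otimes$ for the minimal tensor product and $Y^+$ for the algebra $Y$ with a new unit adjoined. Set
$$
\mathfrak A(Y)=C_b([1,\infty),Y)/C_0([1,\infty),Y).
$$
An \emph{asymptotic homomorphism} $\lambda:A\to Y$ is a family of maps $\lambda_t:A\to Y$, $t\geq1$, such that each $t\mapsto\lambda_t(a)$ is bounded and norm-continuous and the resulting map $A\to\mathfrak A(Y)$ is a $*$-homomorphism. Its homotopy class $[\lambda]\in[[A,Y]]$ depends only on this $*$-homomorphism. These classes are the morphisms of a category of separable $C^*$-algebras, \cite{CH}. By a theorem of Dadarlat, \cite{D}, two separable algebras are shape equivalent if and only if they are isomorphic in this category. A surjective $*$-homomorphism $\theta:C\to A$ is \emph{asymptotically split} when there is an asymptotic homomorphism $\lambda:A\to C$ with $\theta\circ\lambda_t=\id_A$ for all $t$.

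Let $A$ be separable and $B$ stable and $\sigma$-unital, and let $q_B:M(B)\to Q(B)=M(B)/B$ be the quotient map. An extension of $A$ by $B$ is a $*$-homomorphism $\varphi:A\to Q(B)$. It is asymptotically split when $\varphi=q_B\circ\pi_t$ for all $t$, for some asymptotic homomorphism $\pi:A\to M(B)$. It is semi-invertible when $\varphi\oplus\varphi'$ is asymptotically split for some extension $\varphi'$. Two extensions are \emph{stably equivalent} when addition of asymptotically split extensions makes them conjugate by a unitary from $M(B)$. The stable equivalence classes form a semigroup, and $\Ext^{-1/2}(A,B)$ is its group of invertible elements.

Following \cite{MT5}, $A$ is \emph{homotopy symmetric relative to} $A'$ when there is a class $[\psi]\in[[A,A\otimes\K]]$ such that $[\id_A]+[\psi]$ is the composition of a class in $[[A,A']]$ with a class in $[[A',A\otimes\K]]$. If $\psi=0$ is possible, $A$ is \emph{shape dominated} by $A'$. We shall use Theorem 3.3 and Corollary 4.2 of \cite{MT5}:

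\begin{thm}[Manuilov and Thomsen]\label{MT}
Let $A,A'$ be separable and $B$ stable and $\sigma$-unital.
\begin{enumerate}
\item[i)] If $A$ is homotopy symmetric relative to $A'$ and every extension of $A'$ by $B$ is semi-invertible, then so is every extension of $A$ by $B$.
\item[ii)] If $A$ is shape dominated by $A'$ and $CH$ is an isomorphism for $(A',B)$, then it is an isomorphism for $(A,B)$.
\end{enumerate}
\end{thm}

We identify $KK^1(A,B)$ with the group of invertible extensions modulo split ones, \cite{K1}.

\begin{lemma}\label{pullback}
Let $A,B$ be separable, $B$ stable, and let $\varphi:A\to Q(B)$ be semi-invertible. There is an asymptotically split surjection $\theta:C\to A$, with $C$ separable, such that $\varphi\circ\theta$ is invertible. When $[\varphi]=0$ in $\Ext^{-1/2}(A,B)$ it can be arranged that $\varphi\circ\theta$ represents $0$ in $KK^1(C,B)$.
\end{lemma}

\begin{proof}
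Given asymptotically split extensions $\alpha_1,\alpha_2$, set
$$
C=\{(a,m_1,m_2)\in A\oplus M(B)\oplus M(B):\ q_B(m_i)=\alpha_i(a),\ i=1,2\}.
$$
Then $C$ is separable, the projection $\theta:C\to A$ is asymptotically split, and both $\alpha_i\circ\theta$ are split. For the first assertion take $\alpha_1=\alpha_2=\varphi\oplus\varphi'$. When $[\varphi]=0$ we can choose $\alpha_1$ such that $\alpha_2=\varphi\oplus\alpha_1$ is asymptotically split, and this gives the second.
\end{proof}

\subsection{Liftable homomorphisms}
We abbreviate `completely positive contractive' to ccp. A separable $C^*$-algebra $C$ has the LP when every ccp map from $C$ to a quotient $X/I$ lifts to a ccp map $C\to X$. Throughout, $F=C^*(\mathbb F_\infty)$ is the full $C^*$-algebra of the free group on countably many generators. The following facts are standard.
\begin{enumerate}
\item[a1)] $F$ has the LP, and the LP is preserved by tensoring with a separable nuclear algebra, \cite{Ki1}, \cite{Ki2}.
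\item[a2)] A separable algebra $C$ has the LP if and only if every surjective $*$-homomorphism onto $C$ has a ccp right inverse, cf. Theorem 3.1 of \cite{ES}.
\item[a3)] For separable $C$, the ccp maps $C\to X/I$ which have a ccp lift form a point-norm closed set, \cite{A}.
\item[a4)] An extension is invertible if and only if it has a ccp lift, \cite{A}, \cite{K1}.
\end{enumerate}

We call a $*$-homomorphism $\theta:C\to A$ \emph{liftable} when for every surjective $*$-homomorphism $q:X\to A$ there is a ccp map $s:C\to X$ with $q\circ s=\theta$. Shulman has shown that an extension of an algebra with the LP by another has the LP, \cite{S1}. We need a version in which only the quotient map is assumed liftable. The proof uses the patching technique of \cite{A}.

\begin{lemma}\label{LP}
Let $C$ be separable and $\theta:C\to A$ a liftable surjection. Assume that $I=\ker\theta$ has the LP. It follows that $C$ has the LP.
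\end{lemma}

\begin{proof}
Let $q:X\to C$ be a surjective $*$-homomorphism. There are ccp maps $s:C\to X$ and $s':I\to X$ such that $\theta\circ q\circ s=\theta$ and $q\circ s'=\id_I$. Let $\{e_k\}$ be an approximate unit of positive contractions in $I$ which is quasi-central in $C$. Lift $e_k$ to a positive contraction $x_k\in X$, and choose a positive contraction $f_k\in I$ with $\|f_ke_k-e_k\|\leq1/k$. Then
$$
s_k(c)=(1-x_k^2)^{\frac12}s(c)(1-x_k^2)^{\frac12}+x_ks'(f_kcf_k)x_k
$$
defines a ccp map $C\to X$. Since $q(s(c))-c\in I$, we have
$$
\lim_{k\to\infty}\big\|q(s_k(c))-(1-e_k^2)^{\frac12}c(1-e_k^2)^{\frac12}-e_kce_k\big\|=0 .
$$
Quasi-centrality gives $q(s_k(c))\to c$ for all $c$. By a3), $q$ has a ccp right inverse, and a2) applies.
\end{proof}

\subsection{The cylinder}
The next construction is a version, fibred over $A$, of the familiar mapping cylinder of an asymptotic homomorphism.

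\begin{lemma}\label{cylinder}
Let $C$ be separable and $\theta:C\to A$ an asymptotically split surjection with kernel $I$. There is a separable $C^*$-algebra $\widetilde A$ and a $*$-homomorphism $\varepsilon:\widetilde A\to C$ such that $\widetilde\theta=\theta\circ\varepsilon$ is an asymptotically split surjection with kernel $C_0([1,\infty),I)$, and $[\widetilde\theta]\in[[\widetilde A,A]]$ is invertible.
\end{lemma}

\begin{proof}
Let $\lambda$ be an asymptotic splitting of $\theta$. Let $\widetilde A$ consist of the pairs $(a,g)\in A\oplus C_b([1,\infty),C)$ such that
$$
\theta(g(s))=a\ \text{ for all }s,\qquad\lim_{s\to\infty}\|g(s)-\lambda_s(a)\|=0 .
$$
Each condition says that two $*$-homomorphisms agree, so $\widetilde A$ is a $C^*$-algebra. Set $\varepsilon(a,g)=g(1)$. Then $\widetilde\theta(a,g)=a$, the kernel of $\widetilde\theta$ is $C_0([1,\infty),I)$, and $\widetilde A$ is separable. Define
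$$
\mu_t(a)=\big(a,\ s\mapsto\lambda_{\max\{s,t\}}(a)\big),\qquad
h_t(a,g)=\big(a,\ s\mapsto g(\max\{s,t\})\big).
$$
Both expressions lie in $\widetilde A$ and are norm-continuous in $t$. The algebraic defects of $\mu_t$ are the suprema over $s\geq t$ of those of $\lambda_s$. Hence $\mu$ is an asymptotic homomorphism, and clearly $\widetilde\theta\circ\mu_t=\id_A$. Furthermore,
$$
\big\|\mu_t\circ\widetilde\theta(a,g)-h_t(a,g)\big\|=\sup_{s\geq t}\|\lambda_s(a)-g(s)\|\to0 .
$$
The $h_t$ are $*$-endomorphisms with $h_1=\id$, so $h_{1+r(t-1)}$, $r\in[0,1]$, is a homotopy from $\id_{\widetilde A}$ to $(h_t)$. Thus $[\mu]$ is the inverse of $[\widetilde\theta]$.
\end{proof}

\subsection{A key lemma}
Let $A$ be separable. Choose a surjection $\varpi:F\to A^+$, and set $J=\ker\varpi$, $P=\varpi^{-1}(A)$ and $B_F=F\otimes\K$. The ideal $J$ is a countably generated Hilbert $F$-module, so $J\oplus l^2(F)\cong l^2(F)$ by the stabilisation theorem, \cite{K2}. This gives a projection $e\in M(B_F)$ and identifications
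$$
eB_Fe=J,\qquad eM(B_F)e=M(J).
$$
Let $L:P\to M(J)\subseteq M(B_F)$ be given by left multiplication. As $L(J)\subseteq B_F$, there is an extension $\omega:A\to Q(B_F)$ such that $\omega(\varpi(x))=q_{B_F}(L(x))$ for $x\in P$.

\begin{lemma}\label{key}
Assume that $\omega$ is semi-invertible. It follows that there is a separable $C^*$-algebra $\widetilde A$ with the LP and an asymptotically split surjection $\widetilde A\to A$ whose class in $[[\widetilde A,A]]$ is invertible.
\end{lemma}

\begin{proof}
Choose $\omega'$ such that $\omega\oplus\omega'$ is asymptotically split, and set
$$
C=\left\{(a,m)\in A\oplus M_2(M(B_F)):\ \big(q_{B_F}(m_{ij})\big)=\begin{pmatrix}\omega(a)&0\\0&\omega'(a)\end{pmatrix}\right\}.
$$
The projection $\theta:C\to A$ is an asymptotically split surjection with kernel $I=M_2(B_F)$.

We claim that $\theta$ is liftable. Let $(a,m)\in C$ and choose $x\in P$ with $\varpi(x)=a$. Then $y=em_{11}e-L(x)$ lies in $eB_Fe=J$, and
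$$
(a,em_{11}e)=(\varpi(x+y),L(x+y)).
$$
So the ccp map $(a,m)\mapsto(a,em_{11}e)$ takes its values in the range of the injective $*$-homomorphism $(\varpi,L):P\to A\oplus M(J)$. It therefore defines a ccp map $s:C\to P$ with $\varpi\circ s=\theta$. Let $q:X\to A$ be a surjection. By a1), $\varpi$ lifts to a ccp map $s':F\to X^+$, and necessarily $s'(P)\subseteq X$. Then $q\circ s'\circ s=\theta$, which proves the claim.

Let $\widetilde\theta=\theta\circ\varepsilon:\widetilde A\to A$ be as in Lemma \ref{cylinder}. It is liftable because $\theta$ is, and its kernel $C_0([1,\infty),I)$ has the LP by a1). Hence $\widetilde A$ has the LP by Lemma \ref{LP}.
\end{proof}

\section{Semi-invertibility}

\begin{thm}\label{main}
Let $A$ be a separable $C^*$-algebra. The following are equivalent.
\begin{enumerate}
\item[i)] All extensions of $A$ by stable $\sigma$-unital $C^*$-algebras are semi-invertible.
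\item[ii)] All extensions of $A$ by $C^*(\mathbb F_\infty)\otimes\K$ are semi-invertible.
\item[iii)] $A$ is shape equivalent to a separable $C^*$-algebra with the LP.
\item[iv)] There is an asymptotically split surjection onto $A$ from a separable $C^*$-algebra with the LP.
\item[v)] $A$ is homotopy symmetric relative to a separable $C^*$-algebra with the LP.
\end{enumerate}
\end{thm}

\begin{proof}
Trivially i) implies ii). By Lemma \ref{key}, ii) implies both iii) and iv). Each of these implies that $A$ is shape dominated by an algebra with the LP, and hence v). All extensions of an algebra with the LP are invertible by a4), so v) implies i) by Theorem \ref{MT} i).
\end{proof}

The proof shows that the semi-invertibility of the one extension $\omega$ is also equivalent to these conditions. The known cases of automatic semi-invertibility now yield information about shape.

\begin{cor}
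The following algebras are shape equivalent to separable $C^*$-algebras with the LP: separable homotopy symmetric algebras, and in particular separable suspensions; $C^*_r(\mathbb F_n)$ for all $n$; and $C^*_r(SL_2(\mathbb Z))$.
\end{cor}

\begin{proof}
A homotopy symmetric algebra in the sense of \cite{DL} is homotopy symmetric relative to $0$, so it satisfies v). The group algebras satisfy ii) by \cite{ST} and \cite{MT4}.
\end{proof}

On the other hand, the algebra with a non-semi-invertible extension in Theorem 1.1 of \cite{MT3} is not shape equivalent to any separable algebra with the LP.

\section{Relation to E-theory}

We regard $KK^*$ and $E^*$ as $\mathbb Z/2$-graded categories of separable $C^*$-algebras, with composition $\circ$, and we identify $Y\otimes\K$ and $Y\otimes M_n$ with $Y$ in them. A $KK$-class and its image in $E$-theory are denoted by the same letter. For stable $B$ we have $E^1(A,B)=E(SA,B)=[[SA,B]]$ by \cite{DL}. The mapping cone of a $*$-homomorphism $\theta:C\to A$ is
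$$
\Cone(\theta)=\{(c,h)\in C\oplus C_0((0,1],A):\ h(1)=\theta(c)\},
$$
and $j_\theta:SA\to\Cone(\theta)$ and $k_\theta:\ker\theta\to\Cone(\theta)$ are the inclusions. We use the following facts, cf. \cite{B2}, \cite{CH}, \cite{CuS}.
\begin{enumerate}
\item[b1)] The Connes--Higson class $\partial\in E^1(A,\ker\theta)$ of a surjection $\theta:C\to A$ is natural for morphisms of short exact sequences. It satisfies $\partial\circ[\theta]=0$ and $[j_\theta]=\pm[k_\theta]\circ\partial$. For an invertible extension it is the image of the $KK^1$-class.
\item[b2)] For any $*$-homomorphism $\theta:C\to A$, a class $x\in KK^1(A,B)=KK(SA,B)$ with $x\circ[\theta]=0$ in $KK^1(C,B)$ has the form $w\circ[j_\theta]$ for some $w\in KK(\Cone(\theta),B)$.
\item[b3)] A class $x\in KK^*(Y,B)$ defines classes $x\otimes1_D\in KK^*(Y\otimes D,B\otimes D)$ which are natural in $D$.
\end{enumerate}
The tensor product in b3) is the minimal one, and it is here that $KK$-theory differs from $E$-theory.

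\subsection{The isomorphism theorem}
The next theorem contains Corollaries 4.3 and 4.4 of \cite{MT5}.

\begin{thm}\label{iso}
Let $A$ be separable. The conditions of Theorem \ref{main} hold if and only if, for every stable $\sigma$-unital $B$, the Connes--Higson construction maps the stable equivalence classes of all extensions of $A$ by $B$ bijectively onto $[[SA,B]]$. In particular, these conditions imply that (\ref{CH}) is an isomorphism.
\end{thm}

\begin{proof}
If the map is bijective, the stable equivalence classes form a group, so all extensions are semi-invertible.

Assume conversely that $A$ is shape equivalent to a separable algebra $A'$ with the LP. All extensions of $A$ are semi-invertible, so we must show that (\ref{CH}) is bijective. Let first $B$ be separable. By \cite{HLT}, $KK^1(A',B)$ is the group of homotopy classes of ccp asymptotic homomorphisms $S^2A'\to SB\otimes\K$, and the map to $E^1(A',B)$ forgets complete positivity. By a1), every $*$-homomorphism $S^2A'\to\mathfrak A(Y)$ has a ccp lift. Applied to cycles and to homotopies, this shows that the composition
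$$
KK^1(A',B)\to\Ext^{-1/2}(A',B)\to[[SA',B]]
$$
is bijective. The first map is surjective by a4), so the second is bijective. Now apply Theorem \ref{MT} ii).

In general write $B=B'\otimes\K$ and let $b\in B'$ be strictly positive. Consider the directed family of subalgebras $B_1=B_1'\otimes\K$, where $B_1'\subseteq B'$ is separable and contains $b$. The inclusions $M(B_1)\subseteq M(B)$ and $Q(B_1)\subseteq Q(B)$ respect sums, stable equivalence and $CH$. Every extension $\varphi:A\to Q(B)$ takes values in some $Q(B_1)$. Indeed, take $B_1=N\cap B$, where $N\subseteq M(B)$ is a separable $C^*$-algebra containing $1\otimes\K$ and $b\otimes\K$ with $\varphi(A)\subseteq q_B(N)$. Likewise, every asymptotic homomorphism $SA\to B$, and every homotopy between such, is asymptotic to one with values in some $B_1$. Surjectivity and injectivity for $B$ thus follow from the separable case.
\end{proof}

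\subsection{A Kazhdan projection and an isometry}\label{construction}
Let $G=SL_3(\mathbb Z)$. By property (T) there is a projection in $C^*(G)$ which acts in every unitary representation as the projection onto the invariant vectors, \cite{V}. Fix pairwise inequivalent finite-dimensional irreducible representations $\pi_1,\pi_2,\dots$ of $G$, of dimensions $d_1,d_2,\dots$. They exist because $G$ is infinite and residually finite. Let $D\subseteq\prod_nM_{d_n}$ be the separable unital $C^*$-algebra generated by the unitaries $u_g=(\overline{\pi_n(g)})_n$, $g\in G$, and let $\rho_n:D\to M_{d_n}$ be the coordinate maps.

Let $m=(m_n)$ be a sequence of positive integers. Let $\pi$ be the direct sum of $m_n$ copies of $\pi_n$ for each $n$, acting on the Hilbert space $H$, and set $W=C^*(\pi(G))+\K(H)$. Let $\mathcal T$ be the Toeplitz algebra, generated by the unilateral shift $v$ on $l^2$. Its symbol map $\sigma:\mathcal T\to C(\T)$ sends $v$ to $z$. We define the separable unital $C^*$-algebra $R=R_m$ by the exact sequence
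\begin{equation}\label{R}
0\to\K(H\otimes l^2)\to W\otimes\mathcal T\to R\to0 .
\end{equation}
Note that $R$ contains $\K(H)\otimes C(\T)$. Fix a rank one projection $e_0\in\K(H)$ and define $\iota:C(\T)\to R$ by $\iota(f)=e_0\otimes f$.

Let $p\in W\otimes_{\max}D$ be the image of the Kazhdan projection under the representation $g\mapsto\pi(g)\otimes u_g$. By Schur's lemma, $p_n=(\id\otimes\rho_n)(p)$ is a projection of rank $m_n$ in $\K(H)\otimes M_{d_n}$. Define $*$-homomorphisms
$$
\kappa:\mathcal T\to R\otimes_{\max}D,\qquad\iota_n:C(\T)\to R\otimes M_{d_n}
$$
by letting $\kappa(x)$ be the image of $p\otimes x$ and $\iota_n(f)=p_n\otimes f$, with the tensor factors rearranged. Then
\begin{equation}\label{kappa}
(\id_R\otimes\rho_n)\circ\kappa=\iota_n\circ\sigma ,
\end{equation}
and $\iota_n$ is an orthogonal sum of $m_n$ $*$-homomorphisms which are unitarily equivalent to $\iota\otimes e_{11}$.

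For a separable algebra $C$ set $\iota_C=\iota\otimes\id_C:C(\T)\otimes C\to R\otimes_{\max}C$. The maximal tensor products of $C$ with (\ref{R}) and with the Toeplitz extension define classes
$$
\eta_C\in E^1(R\otimes_{\max}C,C),\qquad\tau_C\in KK^1(C(\T)\otimes C,C).
$$
By Bott periodicity $\tau_C$ has a right inverse. The map $x\mapsto e_0\otimes x$ is a morphism from the Toeplitz extension to (\ref{R}), so b1) gives
\begin{equation}\label{eta}
\eta_C\circ[\iota_C]=\tau_C .
\end{equation}

\subsection{Tame classes}

\begin{defn}
A class $\xi\in E^*(A,B)$ is \emph{tame} when $\xi=x\circ[\lambda]$ for some separable $Y$, some asymptotic homomorphism $\lambda:A\to Y$ and some $x\in KK^*(Y,B)$.
\end{defn}

Every class in the range of (\ref{CH}) is tame. Indeed, if $\theta$ is as in Lemma \ref{pullback} and $\lambda$ is an asymptotic splitting of $\theta$, then $CH[\varphi]=CH[\varphi\circ\theta]\circ[\lambda]$, and $CH[\varphi\circ\theta]$ comes from $KK$-theory.

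\begin{lemma}\label{transport}
Let $B,C$ be separable, $C$ unital, and let $\xi\in E^i(R\otimes_{\max}C,B)$ be tame. It follows that there is a class $\zeta\in E^i(C(\T)\otimes C,B\otimes D)$ such that
$$
[\id_B\otimes\rho_n]\circ\zeta=m_n\,\xi\circ[\iota_C]\qquad\text{for all }n .
$$
\end{lemma}

\begin{proof}
Write $\xi=x\circ[\lambda]$ with $\lambda:R\otimes_{\max}C\to Y$. The formula $a\otimes d\mapsto(\lambda_t(a)\otimes d)_t$ defines a $*$-homomorphism $(R\otimes_{\max}C)\otimes_{\max}D\to\mathfrak A(Y\otimes D)$. Let
$$
\Psi:\mathcal T\otimes C\to\mathfrak A(Y\otimes D)
$$
be its composition with $\kappa\otimes\id_C$. By (\ref{kappa}),
\begin{equation}\label{coord}
\mathfrak A(\id_Y\otimes\rho_n)\circ\Psi=(\lambda\otimes\id_{M_{d_n}})\circ(\iota_n\otimes\id_C)\circ(\sigma\otimes\id_C).
\end{equation}

We show that the projection $\Psi((1-vv^*)\otimes1)$ is zero, using the argument from Section 1.3 of \cite{MT3}. By functional calculus it is represented by a continuous path $r_t\in Y\otimes D$ which consists of projections for $t\geq t_0$. Fix $n$. By (\ref{coord}), $(\id_Y\otimes\rho_n)(r_t)$ tends to $0$. Being a continuous path of projections, it vanishes on all of $[t_0,\infty)$. The maps $\id_Y\otimes\rho_n$ separate the points of the minimal tensor product $Y\otimes D$, and $t_0$ does not depend on $n$. Hence $r_t=0$ for $t\geq t_0$.

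The projection $(1-vv^*)\otimes1$ generates the ideal $\K\otimes C$. So $\Psi=\psi\circ(\sigma\otimes\id_C)$ for an asymptotic homomorphism $\psi:C(\T)\otimes C\to Y\otimes D$. By (\ref{coord}) we have $[\id_Y\otimes\rho_n]\circ[\psi]=m_n[\lambda]\circ[\iota_C]$ in $E$-theory. By b3), $\zeta=(x\otimes1_D)\circ[\psi]$ has the required property.
\end{proof}

\subsection{The choice of multiplicities}
We choose $m$ by a counting argument. It rests on the shape systems of Blackadar, \cite{B1}; compare also \cite{CaS}.

\begin{lemma}\label{count}
Let $B$ be separable with $E(B,B)\neq0$. There is a sequence $m\in\{1,2\}^{\mathbb N}$ such that no $y\in E(B,B\otimes D)$ satisfies $[\id_B\otimes\rho_n]\circ y=m_n[\id_B]$ for all $n$.
\end{lemma}

\begin{proof}
Set $N=SB\otimes\K$, so that $E(B,B)=[[N,N]]$ and $E(B,B\otimes D)=[[N,N\otimes D]]$. Let $U$ be the universal $C^*$-algebra generated by a sequence of contractions, and write $N$ as the quotient of $U$ by the ideal generated by elements $c_1,c_2,\dots$. Let $N_k$ be the largest quotient of $U$ in which $\|c_i\|\leq1/k$ for $i\leq k$. Then $N=N_\infty=\varinjlim N_k$, with quotient maps $\gamma_{l,k}:N_k\to N_l$. The maps $\gamma_k=\gamma_{k+1,k}$ have the following two properties from \cite{B1}.
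\begin{enumerate}
\item[c1)] If $Z=\varinjlim Z_l$ with surjective connecting maps and $h:N_{k+1}\to Z$ is a $*$-homomorphism, then $h\circ\gamma_k$ lifts to some $Z_l$.
\item[c2)] If $*$-homomorphisms $h_j:N_{k+1}\to Y$ converge pointwise to $h$, then $h_j\circ\gamma_k$ is homotopic to $h\circ\gamma_k$ for all large $j$.
\end{enumerate}
For c1), lift the generators to contractions and use that $1/(k+1)<1/k$. For c2), let $Z_l$ consist of the tuples $(a,(g_j)_{j\geq l})$, where $a\in N_{k+1}$, each $g_j$ is a path in $Y$ from $h(a)$ to $h_j(a)$, and $g_j\to h(a)$ uniformly. Then $\varinjlim Z_l=N_{k+1}$, and c1) applies to the identity map.

Since $\mathfrak A(Y)=\varinjlim C_b([l,\infty),Y)$, c1) shows that the composition of $\gamma_{k+1}$ with an asymptotic homomorphism $N_{k+2}\to Y$ is given, for large $t$, by a continuous path of $*$-homomorphisms $N_{k+1}\to Y$. Hence every class in the range of
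\begin{equation}\label{restr}
\gamma_{\infty,k}^*:[[N,N\otimes D]]\to[[N_k,N\otimes D]]
\end{equation}
has the form $[h\circ\gamma_k]$ for a $*$-homomorphism $h:N_{k+1}\to N\otimes D$. These $h$ form a separable metrisable space, on which $[h\circ\gamma_k]$ is locally constant by c2). So (\ref{restr}) has countable range.

Assume that every $m\in\{1,2\}^{\mathbb N}$ is realised by some $y$. For each $k$, two classes which realise different sequences then have the same image under (\ref{restr}). Composition with a suitable $\id_N\otimes\rho_n$ gives $[\gamma_{\infty,k}]=2[\gamma_{\infty,k}]$. Thus $[\gamma_{\infty,k}]=0$ in the group $[[N_k,N]]$, for all $k$.

Compose an asymptotic null-homotopy of $\gamma_{\infty,k+2}$ with $\gamma_{k+1}$. The result is given by a path of $*$-homomorphisms $N_{k+1}\to C[0,1]\otimes N$, whose evaluations at $0$ and $1$ converge pointwise to $0$ and $\gamma_{\infty,k+1}$. By c2), $\gamma_{\infty,k}$ is null-homotopic as a $*$-homomorphism, again for all $k$. A null-homotopy of $\gamma_{\infty,k+1}$ is a $*$-homomorphism
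$$
N_{k+1}\to\Cone(\gamma_{\infty,k+1})=\varinjlim_l\Cone(\gamma_{l,k+1})
$$
whose first coordinate is the identity. By c1), $\gamma_{l,k}$ is therefore null-homotopic for some finite $l$. This means that $N$ is shape equivalent to $0$. Hence $[[N,N]]=0$ by \cite{D}, a contradiction.
\end{proof}

\begin{prop}\label{obstruction}
Let $B$ and $m$ be as in Lemma \ref{count}, and let $C$ be separable and unital. If $\xi\in E^i(R_m\otimes_{\max}C,B)$ is tame, then $\xi\circ[\iota_C]$ has no right inverse in $E^i(B,C(\T)\otimes C)$.
\end{prop}

\begin{proof}
If $s$ were a right inverse and $\zeta$ is as in Lemma \ref{transport}, then $y=\zeta\circ s$ would contradict the choice of $m$.
\end{proof}

\subsection{The counterexamples}

\begin{thm}\label{counter}
Let $B$ be a separable stable $C^*$-algebra with $E(B,B)\neq0$. There is a separable $C^*$-algebra $A$ such that
$$
CH:\ \Ext^{-1/2}(A,B)\to[[SA,B]]
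$$
is neither injective nor surjective. A non-zero element of its kernel is represented by an invertible extension.
\end{thm}

\begin{proof}
Let $R=R_m$ with $m$ as in Lemma \ref{count}. By split exactness there is a class $r\in KK(B^+,B)$ which has the inclusion $B\to B^+$ as a right inverse.

\emph{Failure of surjectivity.} Set $A_1=R\otimes_{\max}B^+$ and $\xi_1=r\circ\eta_{B^+}\in E^1(A_1,B)$. By (\ref{eta}), $\xi_1\circ[\iota_{B^+}]=r\circ\tau_{B^+}$, which has a right inverse. By Proposition \ref{obstruction}, $\xi_1$ is not tame, so it is not in the range of $CH$.

\emph{Failure of injectivity.} Set $C=C(\T)\otimes B^+$, $X=C(\T)\otimes C$ and $Z=R\otimes_{\max}C$, so that $\iota_C$ maps $X$ to $Z$. Let
$$
A_2=\{(a,g)\in(\mathcal T\otimes Z)\oplus(C(\T)\otimes X):\ (\sigma\otimes\id_Z)(a)=(\id\otimes\iota_C)(g)\}.
$$
The second coordinate is a surjection $\theta:A_2\to C(\T)\otimes X$ with kernel $\K\otimes Z$. The map $(\id\otimes\iota_C,\sigma\otimes\id_X):\mathcal T\otimes X\to A_2$ is a morphism of extensions, so the class of $\theta$ is $\partial=[\iota_C]\circ\tau_X$. Consider
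$$
\nu=r\circ\tau_{B^+}\circ\tau_C\circ\tau_X\in KK^1(C(\T)\otimes X,B),
$$
which has a right inverse. Let $\varphi:A_2\to Q(B)$ be an invertible extension representing $\nu\circ[\theta]\in KK^1(A_2,B)$. In $E$-theory we have $\nu=r\circ\tau_{B^+}\circ\eta_C\circ\partial$ by (\ref{eta}). Since $\partial\circ[\theta]=0$, it follows that $CH[\varphi]=0$.

Assume that $[\varphi]=0$ in $\Ext^{-1/2}(A_2,B)$. Lemma \ref{pullback} gives a surjection $\theta':A'\to A_2$ with an asymptotic splitting $\lambda$ such that $\nu\circ[\theta\circ\theta']=0$ in $KK^1(A',B)$. By b2), $\nu=w\circ[j_{\theta\circ\theta'}]$ for some $w\in KK(\Cone(\theta\circ\theta'),B)$. Since $\theta'\circ\lambda_t=\id$, the formula
$$
\widehat\lambda_t(a,h)=(\lambda_t(a),h)
$$
defines an asymptotic homomorphism $\Cone(\theta)\to\Cone(\theta\circ\theta')$, and $\widehat\lambda\circ j_\theta$ is asymptotic to $j_{\theta\circ\theta'}$. Let $k:Z\to\Cone(\theta)$ be the restriction of $k_\theta$ to the corner $(1-vv^*)\otimes Z$. The class $\xi_2=w\circ[\widehat\lambda\circ k]\in E(Z,B)$ is tame, and b1) gives
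$$
\nu=w\circ[\widehat\lambda]\circ[j_\theta]=\pm\,\xi_2\circ\partial=\pm\,\xi_2\circ[\iota_C]\circ\tau_X
$$
in $E$-theory. Thus $\xi_2\circ[\iota_C]$ has a right inverse, contrary to Proposition \ref{obstruction}. Hence $[\varphi]\neq0$.

Finally, set $A=A_1\oplus A_2$. Each $A_i$ is a retract of $A$ and $CH$ is natural, so both failures persist for $A$.
\end{proof}

In particular, $KK^1(A,B)\to E^1(A,B)$ is neither injective nor surjective for these algebras. The theorem leaves room only for degenerate positive statements about a fixed ideal.

\begin{cor}
Let $B$ be separable and stable. The map (\ref{CH}) is surjective for all separable $A$ if and only if its target is zero for all separable $A$. It is injective for all separable $A$ if and only if its domain is zero for all separable $A$.
\end{cor}

\begin{proof}
By Theorem \ref{counter}, either property of $CH$ forces $E(B,B)=0$, and hence $[[SA,B]]=0$ for all $A$. Both assertions follow.
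\end{proof}

\begin{cor}
Let $B$ be as in Theorem \ref{counter}. The functor $\Ext^{-1/2}(\,\cdot\,,B)$ does not turn all $KK$-equivalences into isomorphisms. Hence the pairing of \cite{MT5} has no analogue, associative and extending the action of $*$-homomorphisms, with $KK(A',A)$ or $E(A',A)$ in place of $[[A',A]]$.
\end{cor}

\begin{proof}
Let $A$ be as in Theorem \ref{counter}. By \cite{C}, the canonical $*$-homomorphism $qA\to A$ is a $KK$-equivalence, and the homotopy classes of $*$-homomorphisms $qA\to qA\otimes\K$ form a group. Thus $qA$ is homotopy symmetric, and $CH$ is an isomorphism for $(qA,B)$ by Theorem \ref{iso}. By naturality, $\Ext^{-1/2}(A,B)\to\Ext^{-1/2}(qA,B)$ is identified with (\ref{CH}), which is not bijective.
\end{proof}

\section{Extensions by the compact operators}

For $B=\K$ the algebra $R$ restricts all extensions, semi-invertible or not. The argument uses only the definitions of Section \ref{construction}. Here we take $m_n=nd_n$, and we let $b\in K_1(R)$ be the class of the unitary $\iota(z)+1-\iota(1)$. For an extension $\varphi$ of an algebra $A$ by $\K$, let $\ind_\varphi:K_1(A)\to\mathbb Z$ be the map given by the Fredholm index.

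\begin{thm}\label{index}
The extension (\ref{R}) has index $-1$ on $b$, while $\ind_\varphi(b)\leq0$ for every extension $\varphi$ of $R$ by $\K$.
\end{thm}

\begin{proof}
The first assertion holds because $e_0\otimes v+(1-e_0)\otimes1$ has index $-1$.

The element $w=\kappa(v)+1-\kappa(1)$ is an isometry in $R\otimes_{\max}D$. By (\ref{kappa}), its image $w_n=\iota_n(z)+1-\iota_n(1)$ in $R\otimes M_{d_n}$ is a unitary of class $m_nb$. The $C^*$-algebra $(M(\K)\otimes D)/(\K\otimes D)$ contains commuting images of $Q(\K)$ and $D$, so $\varphi$ induces a $*$-homomorphism
$$
\varphi_D:R\otimes_{\max}D\to(M(\K)\otimes D)/(\K\otimes D).
$$
Lift the isometry $\varphi_D(w)+1-\varphi_D(1)$ to an element $V\in M(\K)\otimes D$. Since $V^*V-1\in\K\otimes D$, there is a projection $f\in\K$, of rank $l$ say, such that
$$
\|(V^*V-1)((1-f)\otimes1)\|<1 .
$$
Set $V_n=(\id\otimes\rho_n)(V)$. By this estimate $V_n$ is injective on the range of $(1-f)\otimes1_{d_n}$, which has codimension $ld_n$. Hence $\dim\ker V_n\leq ld_n$. On the other hand, $V_n$ lifts the unitary $(\varphi\otimes\id)(w_n)+1-(\varphi\otimes\id)(1)$, so it is a Fredholm operator of index $m_n\ind_\varphi(b)$. Thus
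$$
nd_n\ind_\varphi(b)\leq ld_n
$$
for all $n$, and it follows that $\ind_\varphi(b)\leq0$.
\end{proof}

\begin{cor}\label{calkin}
Every $*$-endomorphism of the Calkin algebra acts on $K_1(Q(\K))=\mathbb Z$ as multiplication by a non-negative integer. In particular, every automorphism preserves the index, and none maps the image of the unilateral shift to its adjoint.
\end{cor}

\begin{proof}
Let $\varphi:R\to Q(\K)$ be the inclusion given by (\ref{R}). If an endomorphism $\Phi$ acts as multiplication by $k$, then $-k=\ind_{\Phi\circ\varphi}(b)\leq0$.
\end{proof}

One might hope to restore the surjectivity of (\ref{CH}) by admitting formal differences of arbitrary extensions. This fails too.

\begin{cor}
Let $A=R\otimes C(\mathbb S^2)$. The Connes--Higson classes of all extensions of $A$ by $\K$ generate a proper subgroup of $[[SA,\K]]$.
\end{cor}

\begin{proof}
Let $\beta\in K_0(C(\mathbb S^2))$ be the Bott element. For each $k\in\mathbb Z$, the class $[1]+k\beta$ is that of a line bundle, and hence of a projection $f_k$ in a matrix algebra over $C(\mathbb S^2)$. Given an extension $\varphi$ of $A$ by $\K$, apply Theorem \ref{index} to the extension $a\mapsto(\varphi\otimes\id)(a\otimes f_k)$ of $R$. This gives
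$$
\ind_\varphi(b\times[1])+k\ind_\varphi(b\times\beta)\leq0
$$
for all $k$, so $\ind_\varphi(b\times\beta)=0$. But if $\delta\in KK(C(\mathbb S^2),\mathbb C)$ takes the value $1$ on $\beta$, then $\delta\circ\eta_{C(\mathbb S^2)}\in E^1(A,\mathbb C)$ takes the value $\pm1$ on $b\times\beta$.
\end{proof}

We do not know whether $C^*(\mathbb F_\infty)\otimes\K$ can be replaced by $\K$ in condition ii) of Theorem \ref{main}.

\end{document}
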